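\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

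\begin{document}

\title{A Weil--Petersson metric on outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A marked metric graph determines an inner product on the first $\ell^2$--homology of the free group $\FF_r$. We use this to define a piecewise Riemannian metric on outer space. For a closed surface, the same construction gives the Weil--Petersson metric. Aougab, Clay and Rieck showed that the earlier, thermodynamic, analogs of the Weil--Petersson metric fail to detect the dynamics of $\Out(\FF_r)$. For the new metric we prove counterparts of the theorems of Masur, Daskalopoulos--Wentworth and Masur--Wolf, and of Brock's upper bound on volume. The completion is the space of free splittings with cyclic vertex groups. An outer automorphism has positive translation length exactly when it grows exponentially. The isometry group is $\Out(\FF_r)$ for $r\geq 3$. Finally, translation length bounds the $\ell^2$--torsion of the mapping torus.
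\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper constructs a metric on the Culler--Vogtmann outer space $CV(\FF_r)$~\cite{CV} that serves $\Out(\FF_r)$ in the way that the Weil--Petersson metric serves the mapping class group. Much of the value of the classical metric to group theory rests on four facts.
\begin{itemize}
\item Its completion is obtained by pinching curves (Masur~\cite{Masur}).
\item A mapping class has positive translation length exactly when it has a pseudo-Anosov component (Daskalopoulos--Wentworth~\cite{DW}).
\item Its isometries are induced by mapping classes (Masur--Wolf~\cite{MW}).
\item Translation length bounds the volume of the mapping torus (Brock~\cite{Brock}).
\end{itemize}

Aougab, Clay and Rieck~\cite{ACR} examined two candidates for such a metric on outer space, both coming from the thermodynamic formalism. They found that for $r\geq4$ the whole of $\Out(\FF_r)$ fixes a point in the completion of each. Our results show that a different choice succeeds.
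\begin{quote}
\emph{A single construction gives the Weil--Petersson metric on Teichm\"uller space and a metric on outer space for which all four facts have counterparts.}
\end{quote}
We recall the earlier metrics first, and then describe the construction and state the theorems.

\subsection{Earlier Metrics on Outer Space}

The best understood metric on outer space is the Lipschitz metric. Its isometries were determined by Francaviglia--Martino~\cite{FM} and its completion by Algom-Kfir~\cite{AK}. It is an asymmetric Finsler metric, and corresponds to Thurston's metric on Teichm\"uller space.

Work on a Riemannian metric has followed two routes. The first starts from the Thurston--Wolpert description of the Weil--Petersson metric as the Hessian of the length of a random geodesic~\cite{Wolpert,Bonahon}, which McMullen recast in thermodynamic terms~\cite{McMullen}. Pollicott--Sharp~\cite{PS} and Kao~\cite{Kao} carried this over to a single graph, and the resulting pressure and entropy metrics were extended to outer space in~\cite{ACR}. The fixed point appears because entropy can concentrate on one subgraph, after which the rest of the graph can be changed for free. See~\cite{ACH} for later work in this direction.

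The second route uses the tropical Jacobian, that is, the inner product that a metric graph induces on $H_1(\FF_r;\RR)$; see Baker~\cite{Baker} and Ji~\cite{Ji}. The Jacobian ignores separating edges and is unchanged by automorphisms that act trivially on homology. Ji combines it with the simplicial metric to obtain complete invariant metrics.

\subsection{The Harmonic Metric}

We replace ordinary homology by $\ell^2$--homology. Let $H$ be the space of square-summable $1$--cycles on the universal cover of a marked graph. This space does not depend on the marked graph, and it has von Neumann dimension $r-1$. A metric tree $T$ in unprojectivized outer space defines an invariant inner product on $H$, the energy
\[ q_T(z)=\sum_{\eps\subset T}\ell(\eps)\abs{z(\eps)}^2, \]
where the sum is over the edges of $T$. We realize $CV(\FF_r)$ as the set of $T$ for which $q_T$ has Fuglede--Kadison determinant one. Writing $\Tr$ for the von Neumann trace, we define the \emph{harmonic metric} by
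\begin{equation}\label{eq:metric}
\norm{\dot q}_q^2=\Tr\bigl((q^{-1}\dot q)^2\bigr).
\end{equation}
Its distance function is denoted $d$. A closed Riemann surface also defines an inner product on the $\ell^2$--homology of its fundamental group, through the $L^2$ harmonic forms on its universal cover. So \eqref{eq:metric} makes sense on Teichm\"uller space too.

\begin{theorem}\label{th:construction}
Let $r\geq2$.
\begin{enumerate}
\item Formula \eqref{eq:metric} defines an $\Out(\FF_r)$--invariant, piecewise analytic Riemannian metric on $CV(\FF_r)$. The map $T\mapsto q_T$ is an equivariant injection into a complete $\mathrm{CAT}(0)$ space, and it preserves the lengths of paths.
\item On the Teichm\"uller space of a closed surface of genus at least $2$, formula \eqref{eq:metric} gives $\frac{2}{3\pi}$ times the Weil--Petersson metric tensor.
\item Each $T\in CV(\FF_r)$ determines a geodesic current whose length, as a function on $CV(\FF_r)$, has its unique minimum at $T$. The Hessian of this function at $T$ is the harmonic metric.
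\end{enumerate}
\end{theorem}

By the third statement, the harmonic metric also has a Thurston--Wolpert description. Its random geodesic comes from potential theory, whereas that of the entropy metric comes from the measure of maximal entropy. On a closed hyperbolic surface both give the Liouville current.

\subsection{The Completion}

Outer space lies in the free splitting complex $\FS(\FF_r)$, which we topologize by the $\ell^1$--distance between barycentric coordinates. The \emph{augmented outer space} $\cA(\FF_r)\subseteq\FS(\FF_r)$ consists of the splittings whose vertex groups are trivial or infinite cyclic. These arise from marked graphs by pinching disjoint embedded loops.

\begin{theorem}\label{th:completion}
For $r\geq2$, the identity of $CV(\FF_r)$ extends to an equivariant homeomorphism from the completion of $(CV(\FF_r),d)$ to $\cA(\FF_r)$. The completion contains isometric copies of Euclidean space $\RR^{r-2}$. The quotient $CV(\FF_r)/\Out(\FF_r)$ has finite volume.
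\end{theorem}

Thus pinching a loop takes finite length, while shrinking a subgraph of higher rank takes infinite length. A connected subgraph of rank $b$ carries a submodule of $H$ of dimension $b-1$, whatever the edge lengths are. This is what rules out the shortcuts found in~\cite{ACR}.

\subsection{Translation Lengths}

For $\phi\in\Out(\FF_r)$ set $\tau(\phi)=\lim\frac1n d(T,T\phi^n)$.

\begin{theorem}\label{th:translation}
For $r\geq2$ there is a constant $c_r>0$ such that $\tau(\phi)\geq c_r$ for every exponentially growing $\phi\in\Out(\FF_r)$. If $\phi$ grows polynomially, then $\tau(\phi)=0$.
\end{theorem}

No irreducibility is assumed. The main step is Proposition~\ref{prop:projection}: the projections from $(CV(\FF_r),d)$ to the free splitting complexes of all finitely generated noncyclic subgroups are uniformly coarsely Lipschitz. We then apply results of Handel--Mosher.

\subsection{Isometries}

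\begin{theorem}\label{th:isometries}
For $r\geq3$, the isometry group of $(CV(\FF_r),d)$ is $\Out(\FF_r)$.
\end{theorem}

As in~\cite{FM}, a theorem of Bridson--Vogtmann reduces the problem to isometries that preserve every simplex. We handle these using the flats in the completion.

\subsection{Volumes of Mapping Tori}

Let $\Gamma_\phi=\FF_r\rtimes_\phi\ZZ$. L\"uck--Schick~\cite{LS} proved that the $\ell^2$--torsion $\rho^{(2)}$ of a finite volume hyperbolic $3$--manifold is $-\frac1{6\pi}$ times its volume. Following Clay~\cite{Clay}, we therefore treat $-\rho^{(2)}(\Gamma_\phi)$ as the volume of $\Gamma_\phi$. Let $\lambda(\phi)$ denote the stretch factor of $\phi$.

\begin{theorem}\label{th:torsion}
For $r\geq2$ and every $\phi\in\Out(\FF_r)$,
\[ -\rho^{(2)}(\Gamma_\phi)\leq\frac{\sqrt{r-1}}{4}\,\tau(\phi). \]
If $\phi$ grows exponentially, then also
\[ -\rho^{(2)}(\Gamma_\phi)\leq\frac{r-1}{2}\cdot\frac{\log\lambda(\phi)\,\log\lambda(\phi^{-1})}{\log\lambda(\phi)+\log\lambda(\phi^{-1})}. \]
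\end{theorem}

The first inequality has the same form as the explicit versions of Brock's upper bound due to Kojima--McShane~\cite{KM} and Brock--Bromberg~\cite{BB}. The second is a by-product of the proof. It improves, by a factor of more than six, the bound $3(r-1)\log\lambda(\phi)$ that Clay~\cite{Clay} obtained for irreducible train track maps.

\subsection{Questions}

Several parts of the classical theory are not addressed here. Theorem~\ref{th:construction} gives nonpositive curvature only for the ambient space, and we make no claim about the curvature of $d$. We also do not prove the counterpart of Brock's lower bound on volume.

\begin{question}
Is $-\rho^{(2)}(\Gamma_\phi)$ comparable, with constants depending only on $r$, to the translation length of $\phi$ on the $\mathrm{CAT}(0)$ space of Theorem~\ref{th:construction}?
\end{question}

For $r\geq3$ the quotient $\cA(\FF_r)/\Out(\FF_r)$ is not compact, unlike the completed moduli space of a surface. Any analog of the pants graph must account for this.

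\begin{question}
Is there a natural combinatorial graph quasi-isometric to $(CV(\FF_r),d)$?
\end{question}

\section{Splittings and Traces}\label{sec:prelim}

Here we fix notation for outer space and collect the operator theory that we use. From now on $F=\FF_r$ with $r\geq2$, and we write $CV$, $\cA$ and $\FS$ when the group is $F$.

\subsection{Free splittings and outer space}

A \emph{free splitting} is a minimal simplicial $F$--tree, other than a point, with trivial edge stabilizers and no vertices of valence two. By an \emph{edge} of a splitting we mean an orbit of unoriented edges. We identify it with the one-edge splitting obtained by collapsing the other orbits. A splitting has at most $3r-3$ edges and is determined by them. These sets of edges are the simplices of $\FS$; see~\cite{HM1}. One splitting \emph{refines} another if it has all the edges of the other.

A metric splitting $T$ is recorded by its vector of edge lengths $\ell=(\ell_e)$, extended by zero to all one-edge splittings. We set $\vol(T)=\abs{\ell}_1$ and $x(T)=\ell/\vol(T)\in\FS$. Since $\FS$ has finite dimension, it is complete for the $\ell^1$--distance.

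The splittings on which $F$ acts freely are the universal covers $\widetilde G$ of marked graphs $G$. Let $\cX=\cX(F)$ be the space of such metric splittings, so that $CV=\cX/\RR_{>0}$. The open simplex of $G$ is denoted $\sigma_G$. Every splitting is obtained from a marked graph by collapsing a subgraph, and the components of that subgraph carry the vertex groups. For a finitely generated noncyclic $A\leq F$, let $T|_A\in\cX(A)$ be the minimal $A$--subtree of $T\in\cX$.

A \emph{path} in $\cX$ is a finite concatenation of smooth paths $\ell(t)\in[0,\infty)^{E(G)}$, for marked graphs $G$, along which the edges of length zero form a forest. When sliding edges we also allow $G$ to have vertices of valence one or two. Such a graph represents its core, whose edge lengths are linear in those of $G$.

Fix a basis $x_1,\dots,x_r$ of $F$. The \emph{stretch factor} of $\phi\in\Out(F)$ is
\begin{equation}\label{eq:stretch}
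\lambda(\phi)=\lim_{n\to\infty}\Bigl(\min_{\Phi\in\phi^n}\sum_i\abs{\Phi(x_i)}\Bigr)^{1/n}.
\end{equation}
Either $\lambda(\phi)$ and $\lambda(\phi^{-1})$ both exceed $1$ and $\phi$ grows exponentially, or both equal $1$ and $\phi$ grows polynomially~\cite{BFH1}.

\subsection{The cone of inner products}

Our reference is~\cite[Chapters 1 and 3]{Luck}. A \emph{module} over a group $\Gamma$ is a topological vector space with a $\Gamma$--action that is isomorphic to a closed invariant subspace of some $\ell^2(\Gamma)^n$. A bounded equivariant operator $X$ on a module has a trace $\Tr X$, and the \emph{dimension} of the module is $\Tr1$. We have $\Tr(XY)=\Tr(YX)$. Traces are unchanged by induction to a larger group and by twisting the action by an automorphism.

Given an invariant inner product, put $\norm{X}_2^2=\Tr(X^*X)$. Multiplying $X$ on either side by a contraction does not increase this norm. The Fuglede--Kadison determinant is defined by $\log\det X=\Tr\log\abs{X}$. It is multiplicative, independent of the inner product, and monotone on positive operators. The determinant of an injective block triangular operator is the product of the determinants of its diagonal blocks.

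Let $\cP$ be the cone of invariant inner products that define the topology of a given module. For $q\in\cP$ and a bounded invariant Hermitian form $b$, let $q^{-1}b$ be the operator representing $b$ with respect to $q$, and put $\norm{b}_q^2=\Tr((q^{-1}b)^2)$.

\begin{theorem}[{Andruchow--Larotonda~\cite{AL}, Bowen--Hayes--Lin~\cite{BHL}}]\label{th:cone}
The path metric on $\cP$ defined by these norms is $\delta(q,q')=\norm{\log(q^{-1}q')}_2$, computed with respect to $q$. The completion of $(\cP,\delta)$ is $\mathrm{CAT}(0)$.
\end{theorem}

We will also use the following monotonicity:
\begin{equation}\label{eq:monotone}
q\leq q'\quad\Longrightarrow\quad\norm{b}_{q'}\leq\norm{b}_q.
\end{equation}
To see this, represent the forms by operators using a fixed inner product. Then $\norm{b}_q=\norm{q^{-1/2}bq^{-1/2}}_2$, and $(q')^{-1/2}q^{1/2}$ is a contraction.

\section{The Harmonic Metric}\label{sec:metric}

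We now carry out the construction and prove Theorem~\ref{th:construction}. Its three statements are established in Sections~\ref{subsec:def}, \ref{subsec:surface} and~\ref{subsec:current}, in that order.

\subsection{Square-summable cycles}

A \emph{cycle} on $\widetilde G$ is a complex function $z$ on oriented edges, with $z(\bar\eps)=-z(\eps)$, that satisfies Kirchhoff's law: its values on the edges leaving any vertex sum to zero. An oriented edge $\eps$ points toward a clopen set $U_\eps\subseteq\partial F$. The rule $z(U_\eps)=z(\eps)$ identifies cycles with finitely additive measures of total mass zero on the clopen subsets of $\partial F$. For $U$ clopen, put
\[ q_U(z)=\sum_{g\in F}\abs{z(gU)}^2,\qquad H=\{z\mid q_U(z)<\infty\text{ for every clopen }U\}. \]
Every clopen set is a finite disjoint union of sets $U_\eps$. Hence $H$ is the space of $\ell^2$--cycles of $\widetilde G$ for every marked graph $G$, and its topology does not depend on $G$. The identification between the cycles of two marked graphs is the push-forward by any equivariant cellular map.

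Since $F$ is nonamenable, the boundary map from $\ell^2$ $1$--chains to $\ell^2$ $0$--chains is onto. So $H$ is a module of dimension $-\chi(G)=r-1$. From now on $\cP$ is its cone of inner products.

A one-edge splitting $e$ determines a clopen set up to translation and complementation, and therefore a form $q_e$. For a finitely supported vector $\ell$ set
\[ q_\ell=\sum_e\ell_e\,q_e. \]
We write $q_T$ when $\ell$ is the length vector of $T$. If $T\in\cX$, then $q_T\in\cP$.

An automorphism $\Phi\in\phi$ acts on $\partial F$ and hence on $H$, and $q_T\circ\Phi=q_{T\phi}$. Conjugation by $\Phi$ preserves traces, and inner automorphisms fix every invariant form. Thus $\Out(F)$ acts isometrically on $\cP$, and $T\mapsto q_T$ is equivariant.

\begin{lemma}\label{lem:injective}
The map $T\mapsto q_T$ is injective on $\cX$. The forms $q_e$ associated to the edges of a marked graph are linearly independent.
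\end{lemma}

\begin{proof}
In the Cayley tree choose a vertex $o$ and an $\ell^2$--chain $w$ with $\partial w=-o$. For $\gamma\in F$ the chain $z_n=[o,\gamma^no]+\gamma^nw-w$ lies in $H$. Its push-forward under an equivariant map $f$ to $T$ differs from the segment $[f(o),\gamma^nf(o)]$ by a chain whose norm is bounded independently of $n$. Therefore $q_T(z_n)/n$ converges to the translation length of $\gamma$ in $T$. These lengths determine $T$~\cite{CM}. For the second statement, a linear map that is injective on an open cone is injective.
\end{proof}

\subsection{Definition of the metric}\label{subsec:def}

Fix $q_0\in\cP$ and put $\fD(q)=\log\det(q_0^{-1}q)$. The difference $\fD(q\phi)-\fD(q)$ does not depend on $q$, so it defines a homomorphism $\Out(F)\to\RR$. This homomorphism vanishes because $\Out(F)$ has finite abelianization. Hence $\fD$ is invariant. It satisfies
\[ \fD(aq)=\fD(q)+(r-1)\log a,\qquad \frac{d}{dt}\fD(q_t)=\Tr(q_t^{-1}\dot q_t). \]
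We identify $CV$ with $\{T\in\cX\mid\fD(q_T)=0\}$.

\begin{definition}
The \emph{speed} of a path in $\cX$ is $\norm{\dot\ell}_\ell=\norm{q_{\dot\ell}}_{q_\ell}$, and its \emph{length} is the integral of its speed. The \emph{harmonic distance} $d(T,T')$ is the infimum of the lengths of paths in $CV$ from $T$ to $T'$.
\end{definition}

By Lemma~\ref{lem:injective}, the squared speed is a positive definite form on $\RR^{E(G)}$. It is analytic in $\ell$ wherever $q_\ell\in\cP$, including along the faces that lie in $\cX$. With Theorem~\ref{th:cone}, this proves Theorem~\ref{th:construction}(1).

Scaling is an isometry of $\cX$. The radial direction has norm $\sqrt{r-1}$ and is orthogonal to the level sets of $\fD$. So $\cX$ is the Riemannian product $CV\times\RR$. In particular, the length of any path in $\cX$ bounds the distance between the projective classes of its endpoints. We use this without further comment.

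We need a concrete formula for the speed. Suppose all edges of $G$ have positive length. Give the $\ell^2$ $1$--chains of $\widetilde G$ the squared norm $\sum\ell(\eps)\abs{z(\eps)}^2$. Let $P$ be the orthogonal projection to $H$, and let $\pi_e$ be the projection to the chains supported on the lifts of $e$. Then $q_\ell^{-1}q_{\dot\ell}$ is the compression to $H$ of $\sum(\dot\ell_e/\ell_e)\pi_e$.

For any clopen $U$ and any $q\in\cP$ we have
\begin{equation}\label{eq:dual}
\Tr(q^{-1}q_U)=\sup_{z\neq0}\frac{\abs{z(U)}^2}{q(z)}.
\end{equation}
Indeed, $q^{-1}q_U=L^*L$ for the map $L\colon H\to\ell^2(F)$ given by $Lz=(z(gU))_g$, and $\Tr(LL^*)$ is the squared norm of the functional $z\mapsto z(U)$. So for any lift $\eps$ of $e$,
\begin{equation}\label{eq:mass}
\mu_e:=\Tr(P\pi_e)=\sup_{z\neq0}\frac{\ell_e\abs{z(\eps)}^2}{q_\ell(z)}\leq1,\qquad\sum_e\mu_e=r-1.
\end{equation}
The numbers $\mu_e$ form the hyperbolic canonical measure of Shokrieh--Wu~\cite{SW}, which is the graph analog of hyperbolic area. Since $\norm{P\pi_eP}_2^2\leq\mu_e$ and $\Tr\pi_e=1$, we obtain
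\begin{equation}\label{eq:upper}
\norm{\dot\ell}_\ell\leq\sum_e\sqrt{\mu_e}\,\frac{\abs{\dot\ell_e}}{\ell_e}
\qquad\text{and}\qquad
\norm{\dot\ell}_\ell^2\leq\sum_e\Bigl(\frac{\dot\ell_e}{\ell_e}\Bigr)^2.
\end{equation}

\subsection{Closed surfaces}\label{subsec:surface}

Let $\Gamma$ be the fundamental group of a closed oriented surface of genus at least $2$. Its first $\ell^2$--cohomology is the space of closed $L^2$ one-forms on the universal cover, modulo the closure of $dC_c^\infty$. A conformal structure defines a quotient inner product $Q$ on this module, realized by harmonic representatives. The dual inner product $q$ on homology is the analog of $q_T$. Duality preserves \eqref{eq:metric}, so we may compute with $Q$.

The next calculation is an equivariant version of the relation between the universal period map and the Weil--Petersson metric; see Nag--Sullivan~\cite{NS} and Takhtajan--Teo~\cite{TT}.

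\begin{proposition}
If $\nu$ is a harmonic Beltrami differential on $X=\mathbb D/\Gamma$, then the variation of $Q$ in the direction $\nu$ satisfies
\[ \Tr\bigl((Q^{-1}\dot Q)^2\bigr)=\frac2{3\pi}\int_X\abs{\nu}^2\,dA, \]
where $dA$ is hyperbolic area.
\end{proposition}

\begin{proof}
Integrals in this proof are with respect to Euclidean area. A form $a\,dz+b\,d\bar z$ has energy $2\int(\abs a^2+\abs b^2)$. In the coframe given by $dz+t\nu\,d\bar z$ and its conjugate, its coefficients are $a-t\bar\nu b$ and $b-t\nu a$ to first order. So the first variation of its energy is $-8\operatorname{Re}\int\nu a\bar b$. The first variation of $Q$ is this expression evaluated on the harmonic representative, for which $a$ is holomorphic and $b$ is antiholomorphic.

Let $\Pi$ be the Bergman projection, with kernel $k(z,w)=\pi^{-1}(1-z\bar w)^{-2}$, and let $B=\overline\Pi\nu\Pi$. Then
\[ Q^{-1}\dot Q=-2\begin{pmatrix}0&B^*\\B&0\end{pmatrix},\qquad \Tr\bigl((Q^{-1}\dot Q)^2\bigr)=8\Tr(\bar\nu\,\overline\Pi\,\nu\,\Pi). \]
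The last trace is the integral over a fundamental domain of $\bar\nu(z)\int_{\mathbb D}k(w,z)^2\nu(w)$. Write $\nu(w)=(1-\abs w^2)^2\overline{\varphi(w)}$ with $\varphi$ holomorphic. The reproducing formula
\[ \varphi(z)=\frac3\pi\int_{\mathbb D}\frac{(1-\abs w^2)^2\varphi(w)}{(1-z\bar w)^4} \]
shows that the integrand equals $\frac1{3\pi}\abs{\nu(z)}^2(1-\abs z^2)^{-2}$. The density of $dA$ is $4(1-\abs z^2)^{-2}$, and the result follows.
\end{proof}

\subsection{Random geodesics}\label{subsec:current}

A \emph{geodesic current} is an $F$--invariant, flip-invariant Radon measure $\eta$ on pairs of distinct points of $\partial F$. Its length in $T'\in\cX$ is $\langle T',\eta\rangle=\sum_e\ell'_e\,\eta(U_e\times U_e^c)$, where $U_e$ is a clopen set representing $e$~\cite{KL}. The current in the next proposition comes from a discrete form of Douglas's formula for the Dirichlet integral.

\begin{proposition}
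For $T\in CV$ there is a current $\eta_T$ such that $\langle T',\eta_T\rangle=\Tr(q_T^{-1}q_{T'})$ for all $T'\in CV$. This length is at least $r-1$, with equality only for $T'=T$. Along a smooth path in $CV$ starting at $T$, its second derivative at $T$ is $\norm{\dot\ell}_\ell^2$.
\end{proposition}

\begin{proof}
A locally constant real function $u$ on $\partial F$ defines the functional $z\mapsto\int u\,dz$ on $H$. Let $Q$ be the inner product dual to $q_T$. Choose a function $\tilde u$ on the vertices of $T$ with boundary values $u$ and finitely supported differential. The functional is the pairing with $d\tilde u$, and the annihilator of $H$ consists of the differentials of $\ell^2$ functions. Hence
\[ Q(u,u)=\min\Bigl\{\sum_\eps\frac{\abs{dh(\eps)}^2}{\ell(\eps)}\Bigm| h-\tilde u\in\ell^2\Bigr\}. \]
Replacing $h$ by $\abs h$ gives $Q(\abs u,\abs u)\leq Q(u,u)$. For disjoint clopen sets $U,V$ and $u=1_U-1_V$, this says that $Q(1_U,1_V)\leq0$.

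So $\eta_T(U\times V)=-Q(1_U,1_V)$ is nonnegative, symmetric, invariant and additive in each variable. It therefore extends to a current. Constant functions give the zero functional, so \eqref{eq:dual} yields
\[ \eta_T(U\times U^c)=Q(1_U,1_U)=\Tr(q_T^{-1}q_U). \]
This proves the formula for the length.

For $M=q_T^{-1}q_{T'}$ we have $\Tr\log M=0$. Therefore $\Tr M-(r-1)=\Tr(M-1-\log M)$. The right side is positive unless $M=1$, in which case $T'=T$ by Lemma~\ref{lem:injective}. It equals $\frac12\Tr((M-1)^2)$ up to terms of third order.
\end{proof}

\section{Length Estimates}\label{sec:estimates}

Four estimates drive the proofs of Theorems~\ref{th:completion}--\ref{th:isometries}. The first two bound length from below, and the other two bound the cost of pinching a loop and of sliding an edge. In this section and the next, $C$ denotes a constant that depends only on $r$ and may change from line to line.

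\subsection{Lower bounds}

\begin{lemma}\label{lem:lower}
There is a constant $K=K(r)$ with the following property. For every free group $B$ of rank between $2$ and $r$, every path in $\cX(B)$ satisfies
\[ \abs{\dot x}_1\leq K\norm{\dot\ell}_\ell\qquad\text{and}\qquad\Bigl|\frac d{dt}\log\vol\Bigr|\leq K\norm{\dot\ell}_\ell. \]
\end{lemma}

\begin{proof}
Consider a piece of the path in the closed cone of a marked graph $G$. Let $\One$ assign length one to every edge of $G$. Then $q_\ell\leq\abs\ell_1\,q_\One$, so \eqref{eq:monotone} gives
\[ \norm{\dot\ell}_\ell\geq\frac{\norm{\dot\ell}_\One}{\abs\ell_1}\geq c\,\frac{\abs{\dot\ell}_1}{\abs\ell_1}. \]
The constant $c$ is positive by Lemma~\ref{lem:injective}. It does not depend on the marking, and there are only finitely many graphs. Both quantities in the statement are at most $2\abs{\dot\ell}_1/\abs\ell_1$.
\end{proof}

In particular $x\colon(CV,d)\to\FS$ is $K$--Lipschitz, and $d$ separates points.

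\begin{lemma}\label{lem:restriction}
Let $B$ be a noncyclic vertex group of a free splitting $S$. If every point of a path $T_t$ in $\cX$ refines $S$, then $T_t|_B$ is a path in $\cX(B)$ whose length is at most that of $T_t$.
\end{lemma}

\begin{proof}
Consider a piece of the path in the closed cone of $G$. Then $G$ refines $S$, so $B$ is carried by a connected subgraph $G_B$. The edge lengths of $T_t|_B$ are linear in those of $G$.

Let $W\subseteq H$ be the submodule of cycles supported over $G_B$. The components of the preimage of $G_B$ are indexed by $F/B$. So $W$ is induced from the module of $\ell^2$--cycles of $B$, and the restriction of $q_{T_t}$ to $W$ is induced from $q_{T_t|_B}$. Induction preserves traces. Hence the speed of $T_t|_B$ is the $\norm\cdot_2$--norm of the compression of $q^{-1}\dot q$ to $W$, which is at most $\norm{q^{-1}\dot q}_2$.
\end{proof}

\subsection{Pinching}

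\begin{lemma}\label{lem:mass}
Let $Y$ be a connected subgraph of rank at most one in a metric marked graph. Suppose that every edge that meets $Y$ but is not contained in $Y$ has length at least $a$. Then $\mu_e\leq C\sqrt{\ell_e/a}$ for every edge $e$ of $Y$.
\end{lemma}

\begin{proof}
Since $\mu_e\leq1$, we may assume $\ell_e<a$. Let $\eps$ be a lift of $e$, and let $z\in H$ have energy one.

Suppose first that $e$ separates $Y$. Then one of the two complementary components is a tree. Sum Kirchhoff's law over the lift of this tree at the corresponding end of $\eps$. This expresses $z(\eps)$ as a sum of values of $z$ on at most $6r$ distinct edges, each of length at least $a$. So $\abs{z(\eps)}^2\leq6r/a$, and \eqref{eq:mass} gives $\mu_e\leq6r\ell_e/a$.

Otherwise, the complement of $e$ in $Y$ is a tree. Its lifts join consecutive lifts $\eps=\eps_0,\eps_1,\dots$ of $e$ along a line. For $k<N$, Kirchhoff's law bounds $\abs{z(\eps_0)-z(\eps_k)}$ by the sum of $\abs z$ over a fixed set of at most $6rN$ edges of length at least $a$. By Cauchy--Schwarz,
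\[ \abs{z(\eps)}\leq\frac1N\sum_{k<N}\abs{z(\eps_k)}+\sqrt{\frac{6rN}a}\leq\frac1{\sqrt{N\ell_e}}+\sqrt{\frac{6rN}a}. \]
Thus $\mu_e\leq2/N+12rN\ell_e/a$. Take $N=\lceil\sqrt{a/\ell_e}\,\rceil$.
\end{proof}

\begin{proposition}\label{prop:holder}
Let $G$ be a marked graph and $Y$ a subgraph whose components have rank at most one. Let $\ell,\ell'\in\cX$ lie in the closed cone of $G$, and suppose that both give length at least $a$ to every edge outside $Y$. Then
\[ d(\ell,\ell')\leq C\bigl(\abs{\ell-\ell'}_1/a\bigr)^{1/4}. \]
\end{proposition}

\begin{proof}
Collapse the edges on which both vectors vanish, and consider the linear segment from $\ell$ to $\ell'$. In its interior, every edge satisfies $\mu_e\leq C\sqrt{\ell_e/a}$. This is Lemma~\ref{lem:mass} for edges of $Y$, and it follows from $\mu_e\leq1$ for the others. By \eqref{eq:upper} the speed is at most $Ca^{-1/4}\sum\ell_e^{-3/4}\abs{\dot\ell_e}$. Integrate, and use $\abs{s^{1/4}-t^{1/4}}\leq\abs{s-t}^{1/4}$.
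\end{proof}

\subsection{Sliding}

Let $e\neq f$ be edges of a metric marked graph, and suppose that an end of $e$ is at the initial vertex of $f$. To \emph{slide} this end along $f$, subdivide $f$ into edges $f'$ and $f''$ of lengths $t\ell_f$ and $(1-t)\ell_f$, and attach the end to the new vertex. As $t$ runs from $0$ to $1$, this gives a path in $\cX$.

\begin{lemma}\label{lem:slide}
If $\ell_f\leq\ell_e$, then this path has speed at most $3\sqrt{(r-1)\ell_f/\ell_e}$.
\end{lemma}

\begin{proof}
We have $\dot q=\ell_f(q_{f'}-q_{f''})$. Let $q(z)=1$. Kirchhoff's law at the lifts of the new vertex gives
\[ \bigl|\sqrt{q_{f'}(z)}-\sqrt{q_{f''}(z)}\bigr|\leq\sqrt{q_e(z)}\leq\ell_e^{-1/2}. \]
The smaller of $q_{f'}(z)$ and $q_{f''}(z)$ is at most $1/\ell_f$. Therefore
\[ \abs{\dot q(z)}\leq\ell_f\,\ell_e^{-1/2}\bigl(2\ell_f^{-1/2}+\ell_e^{-1/2}\bigr)\leq3\sqrt{\ell_f/\ell_e}. \]
This bounds the operator norm of $q^{-1}\dot q$, and $H$ has dimension $r-1$.
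\end{proof}

\section{Proof of Theorem~\ref{th:completion}}\label{sec:completion}

We identify the completion $\overline{CV}$ of $(CV,d)$ in Section~\ref{subsec:completion}. The flats are found in Section~\ref{subsec:flats}, and the volume is estimated in Section~\ref{subsec:volume}.

\subsection{The completion}\label{subsec:completion}

By Lemma~\ref{lem:lower}, the map $x$ extends to an equivariant $K$--Lipschitz map $x\colon\overline{CV}\to\FS$. For $y\in\FS$, let $a(y)$ be half the length of the shortest edge of $y$. Every point of $\FS$ at distance less than $2a(y)$ from $y$ refines $y$.

\begin{lemma}\label{lem:image}
The image of $x$ is contained in $\cA$.
\end{lemma}

\begin{proof}
Let $(T_n)$ be a Cauchy sequence with $x(T_n)\to y$, and suppose that $y$ has a noncyclic vertex group $B$. Put $a=a(y)$. Fix $n$ so that $\abs{x(T_n)-y}_1<a$ and $d(T_n,T_m)<a/K$ for all $m\geq n$.

Every point on a path of length less than $a/K$ from $T_n$ to $T_m$ refines $y$. By Lemmas~\ref{lem:lower} and~\ref{lem:restriction}, the function $\log\bigl(\vol(T|_B)/\vol(T)\bigr)$ changes by at most $2a$ along such a path. But $\vol(T_m|_B)/\vol(T_m)\leq\abs{x(T_m)-y}_1\to0$. This is a contradiction.
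\end{proof}

\begin{lemma}\label{lem:connected}
Any two marked graphs that refine a point $y\in\cA$ are joined by a sequence of collapses and expansions through marked graphs that refine $y$.
\end{lemma}

\begin{proof}
Let $G$ refine $y$, and let $Y$ be the subgraph that is collapsed in $y$. After collapsing a maximal forest of $Y$, we may assume that $Y$ is a union of disjoint loop edges. Then $\widetilde G$ is recovered from $y$ as follows. Replace each vertex with nontrivial stabilizer $\langle\gamma\rangle$, equivariantly, by a line that $\gamma$ translates by one edge. For each of the finitely many $\langle\gamma\rangle$--orbits of edges at this vertex, choose a vertex of the line at which to attach a representative.

Two such graphs differ only in these choices. Moving one choice to an adjacent vertex slides an end of an edge around the loop. This is an expansion followed by a collapse, and it keeps every edge of $y$.
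\end{proof}

\begin{proposition}\label{prop:completion}
The map $x\colon\overline{CV}\to\cA$ is a homeomorphism.
\end{proposition}

\begin{proof}
Let $y\in\cA$ and let $G$ refine $y$. Proposition~\ref{prop:holder} applies, with $a=a(y)$, to the volume one representatives of the points of $\overline{\sigma_G}\cap CV$ within $a(y)$ of $y$. So as these points tend to $y$, they converge to a point $\iota(y)\in\overline{CV}$. The limit does not change if $G$ is replaced by a collapse that is a marked graph refining $y$. By Lemma~\ref{lem:connected}, it is therefore independent of $G$.

If $y'\in\cA$ and $\abs{y'-y}_1<a(y)$, then any marked graph refining $y'$ also refines $y$. Passing to the limit in Proposition~\ref{prop:holder} gives
\[ d\bigl(\iota(y),\iota(y')\bigr)\leq C\bigl(\abs{y-y'}_1/a(y)\bigr)^{1/4}. \]
Thus $\iota\colon\cA\to\overline{CV}$ is continuous. By Lemma~\ref{lem:image}, both $x\circ\iota$ and $\iota\circ x$ are defined. They are continuous and restrict to the identity on the dense subset $CV$, so they are identity maps.
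\end{proof}

From now on we identify $\overline{CV}$ with $\cA$.

\subsection{Flats}\label{subsec:flats}

Let $R$ be a marked rose with petals $e_0,\dots,e_{r-1}$. Let $\Delta\subset\cA$ be the open face of $\sigma_R$ on which only $\ell_0$ vanishes.

\begin{proposition}\label{prop:flat}
The coordinates $(\log\ell_1,\dots,\log\ell_{r-1})$ define an isometry from $(\Delta,d)$ to the Euclidean space $\RR^{r-1}/\RR(1,\dots,1)$.
\end{proposition}

\begin{proof}
Take two points of $\Delta$, with lengths scaled so that the ratios $w_i=\ell_i'/\ell_i$ satisfy $\sum\log w_i=0$. Let $T_s$ and $T_s'$ be obtained from them by giving $e_0$ length $s$. By \eqref{eq:upper}, the path from $T_s$ to $T_s'$ that is linear in the logarithms has length at most $(\sum\log^2w_i)^{1/2}$.

For the lower bound, let $P_s$ be the projection to $H$ associated to $T_s$. The operator $M_s=q_{T_s}^{-1}q_{T'_s}$ is the compression to $H$ of $\pi_0+\sum w_i\pi_i$. By \eqref{eq:mass} and Lemma~\ref{lem:mass},
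\[ \norm{P_s-(1-\pi_0)}_2^2=2(r-1)-2\sum_{i\geq1}\mu_i=2\mu_0\longrightarrow0 \]
as $s\to0$. Hence $\Tr M_s^k\to\sum w_i^k$ for every $k\geq0$. The spectra lie in a fixed compact subset of $(0,\infty)$, so the spectral measure of $M_s$ converges to the sum of the point masses at the $w_i$. By Theorem~\ref{th:cone},
\[ d(T_s,T_s')\geq\min_{c\in\RR}\norm{\log M_s-c}_2\longrightarrow\Bigl(\sum\log^2w_i\Bigr)^{1/2}.\qedhere \]
\end{proof}

\subsection{Volume}\label{subsec:volume}

There are finitely many orbits of simplices, so the next statement finishes the proof of Theorem~\ref{th:completion}.

\begin{proposition}
The simplex of a trivalent marked graph has finite volume.
\end{proposition}

\begin{proof}
Use the coordinates $u_e=\log\ell_e$ on its cone, and put $\omega=\max u_e-\min u_e$. By \eqref{eq:upper}, all eigenvalues of the metric tensor are at most one. We claim that one of them is at most $C\exp(-\omega/6r)$.

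We may assume that $\omega$ is large. Divide the edges into two nonempty classes, short and long, so that the ratio of any short length to any long length is at most $\kappa=\exp(-\omega/3r)$. Some vertex meets both classes. There are three possibilities at this vertex.
\begin{itemize}
\item It has one short half-edge, belonging to $f$. Then Kirchhoff's law gives $\mu_f\leq2\kappa$.
\item It has two short half-edges that form a loop $f$. Then $\mu_f\leq C\sqrt\kappa$ by Lemma~\ref{lem:mass}.
\item It meets two distinct short edges. Then sliding the long edge along their union gives a tangent vector whose Euclidean norm in the coordinates $u$ is at least one. By Lemma~\ref{lem:slide}, its squared speed is at most $C\kappa$.
\end{itemize}
In the first two cases $\partial/\partial u_f$ has squared speed at most $\mu_f$. This proves the claim.

The volume density therefore decays exponentially in $\omega$, which is a norm on $\RR^{E(G)}/\RR\One$. The slab $\{0\leq\fD\leq1\}$ meets every line parallel to $\One$ in an interval of the same length, so it has finite volume. This slab is the Riemannian product of the simplex with an interval.
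\end{proof}

\section{Proof of Theorem~\ref{th:translation}}\label{sec:translation}

We first show that a short path cannot change all the edges of the induced splitting of a subgroup, no matter how small a part of the graph that subgroup occupies. Let $s_0=1/(3rK)$, where $K$ is the constant of Lemma~\ref{lem:lower}.

\begin{proposition}\label{prop:projection}
Let $A\leq F$ be finitely generated and noncyclic, and let $T,T'\in CV$. The distance in the $1$--skeleton of $\FS(A)$ between any edge of $T|_A$ and any edge of $T'|_A$ is at most $d(T,T')/s_0+2$.
\end{proposition}

\begin{proof}
Cutting a path into pieces reduces the proposition to the following statement. Suppose $A\leq B$, where $B$ is free of rank at most $r$, and suppose $T,T'\in\cX(B)$ are joined by a path of length at most $s_0$. Then $T|_A$ and $T'|_A$ have a common edge.

We induct on the rank of $B$. A longest edge $e$ of $T$ satisfies $x_e(T)\geq1/(3r-3)>Ks_0$. By Lemma~\ref{lem:lower}, every point of the path refines the one-edge splitting $e$.

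If $A$ has no fixed point in this splitting, then its minimal subtree there is a free splitting of $A$. Both $T|_A$ and $T'|_A$ collapse to it, so they have a common edge.

Otherwise $A$ lies in a vertex group $B'$. This group is noncyclic and has smaller rank than $B$; in particular, this case does not occur in rank two. By Lemma~\ref{lem:restriction}, the trees $T|_{B'}$ and $T'|_{B'}$ are joined by a path of length at most $s_0$, and the inductive hypothesis applies.
\end{proof}

We use three results about outer automorphisms.
\begin{enumerate}
\item[(a)] An exponentially growing $\phi$ has a nonempty set of attracting laminations, which it permutes and whose size is bounded in terms of $r$. Each lamination is carried by a unique smallest conjugacy class of free factors, and these factors are noncyclic~\cite[Sections 2.6, 3.1 and 3.2]{BFH1}.
\item[(b)] Suppose that an outer automorphism of a free group $A$ has an attracting lamination carried by no proper free factor. Then its stable translation length on $\FS(A)$ is positive~\cite{HM2}. It is in fact bounded below by a positive constant depending only on the rank of $A$~\cite[Theorem A]{HM3}.
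\item[(c)] A polynomially growing $\phi$ has a positive power represented by a homotopy equivalence $f$ of a marked graph, with edges $e_1,\dots,e_m$, of the following form. The map fixes all vertices and $f(e_i)=v_ie_iu_i$, where $u_i$ and $v_i$ are closed paths, possibly trivial, that cross only $e_1,\dots,e_{i-1}$~\cite{BFH1,BFH2}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:translation}]
Suppose that $\phi$ grows exponentially. By (a), there is a $k\geq1$, bounded in terms of $r$, such that $\phi^k$ fixes an attracting lamination $\Lambda$. It then fixes the conjugacy class of the smallest free factor $A$ carrying $\Lambda$, and so restricts to some $\psi\in\Out(A)$. An attracting neighborhood of a generic leaf restricts to one in the space of lines of $A$. Thus $\Lambda$ is an attracting lamination of $\psi$, and no proper free factor of $A$ carries it.

We have $(T\phi^{kn})|_A=(T|_A)\psi^n$. By Proposition~\ref{prop:projection}, the number $k\tau(\phi)/s_0$ is at least the stable translation length of $\psi$ on $\FS(A)$. Now (b) gives the constant $c_r$.

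Suppose next that $\phi$ grows polynomially, and let $f$ represent $\phi^k$ as in (c). Then $f=f_m\circ\dots\circ f_1$, where $f_i$ agrees with $f$ on $e_i$ and fixes the other edges. For $0<\kappa<1$, let $T_\kappa$ give $e_i$ length $\kappa^{-i}$. Sliding the two ends of $e_i$ around $u_i$ and $v_i$ returns the same metric graph, with its marking changed by $f_i$.

By Lemma~\ref{lem:slide}, each slide along a single edge has length at most $3\sqrt{(r-1)\kappa}$. The number of slides does not depend on $\kappa$. Hence $k\tau(\phi)\leq d(T_\kappa,T_\kappa\phi^k)\to0$ as $\kappa\to0$.
\end{proof}

\section{Proof of Theorem~\ref{th:isometries}}\label{sec:isometries}

Throughout this section $r\geq3$. We first reduce to an isometry that preserves every simplex. Such an isometry fixes the flats of Proposition~\ref{prop:flat}, and we then work inward one dimension at a time. The first step is topological; compare~\cite{FM}.

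\begin{lemma}\label{lem:simplices}
Every homeomorphism of $CV$ permutes the open simplices, and does so in the same way as a unique element of $\Out(F)$.
\end{lemma}

\begin{proof}
A point of $\sigma_G$ has a neighborhood that is the product of a Euclidean space and one cone for each vertex $v$ of $G$. The cone is over the complex of trees with $n_v$ labeled leaves, where $n_v$ is the valence of $v$. This complex is homotopy equivalent to a wedge of $(n_v-2)!$ spheres of dimension $n_v-4$~\cite{Vogtmann}. So the local homology of $CV$ at the point has rank $\prod_v(n_v-2)!$.

This rank increases strictly when an edge is collapsed, because $(m-2)!\,(n-2)!<(m+n-4)!$ for $m,n\geq3$. The open simplices are therefore the components of its level sets. Hence a homeomorphism induces an automorphism of the poset of marked graphs.

The minimal elements of this poset are the roses. A graph is \emph{reduced}, meaning that it has no separating edge, exactly when it is the least upper bound of the roses below it. So the subposet of reduced graphs is preserved. Bridson--Vogtmann~\cite{BV} proved that the automorphism group of its realization, the spine, is $\Out(F)$. It remains to show that a poset automorphism fixing all reduced graphs is trivial.

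Let $G$ be reduced. A one-edge expansion $G+e$ is given by a partition of the directions at a vertex $v$ into two sets, each of size at least two. Group the directions at $v$ into \emph{blocks}, one for each component of $G-v$. Each block contains at least two directions, and $e$ is separating exactly when its partition splits no block.

Suppose that $G+e$ is sent to $G+e'$, where $e\neq e'$ are separating. After exchanging $e$ and $e'$ if necessary, there are two blocks at the vertex of $e'$ that are separated by $e'$ and not by $e$. Choose one direction from each, and let $s$ be the partition that splits off these two directions. Then $G+s$ is reduced, and hence fixed. It has a common refinement with $G+e$ but none with $G+e'$, which is a contradiction.

So every one-edge expansion of a reduced graph is fixed. Every graph that is not reduced is a least upper bound of such expansions.
\end{proof}

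\begin{lemma}\label{lem:fix flat}
An isometry $\Psi$ of $\cA$ that preserves every open simplex of $CV$ fixes each flat $\Delta$ of Proposition~\ref{prop:flat} pointwise.
\end{lemma}

\begin{proof}
Let $\Delta$ be the face $\ell_0=0$ of the rose $R$. For $i\neq j$, let $\sigma_{ij}$ be the simplex of the rose obtained from $R$ by sliding an end of $e_i$ once around $e_j$. This rose has every edge of $R$ except $e_j$. So $\Delta$ is the intersection of the closures of $\sigma_R$ and $\sigma_{10}$ in $\cA$, and $\Psi$ preserves it.

Let $y\in\Delta$ and $i,j\geq1$. Lemma~\ref{lem:lower} gives $d(y,\sigma_{ij})\geq x_j(y)/K$. If $\ell_j\leq\ell_i$, then Lemma~\ref{lem:slide}, applied to points of $\sigma_R$ tending to $y$, gives $d(y,\sigma_{ij})\leq3\sqrt{(r-1)\ell_j/\ell_i}$. Consider the $\Psi$--invariant sets
\[ \Omega_j=\{y\in\Delta\mid d(y,\sigma_{ij})\geq1/(rK)\text{ for all }i\neq0,j\}. \]
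The two bounds show that, for some $c>0$,
\[ D_j:=\{\ell_j=\max_i\ell_i\}\subseteq\Omega_j\subseteq\{\ell_j\geq c\max_i\ell_i\}. \]

In logarithmic coordinates $D_j$ is a closed cone, and $\Omega_j$ lies within bounded distance of it. By Proposition~\ref{prop:flat}, the restriction $\Psi|_\Delta$ is a Euclidean isometry. Its linear part must preserve each $D_j$, and hence each ray $\bigcap_{j\neq k}D_j$. These rays span, so $\Psi|_\Delta$ is a translation. It preserves the nonempty bounded set $\bigcap_j\Omega_j$, so it is the identity.
\end{proof}

\begin{lemma}\label{lem:inward}
Let $\sigma$ be an open simplex of $CV$, and let $\Delta\subset\cA$ be an open face of $\sigma$ of codimension one. An isometry of $\cA$ that preserves $\sigma$ and fixes $\Delta$ pointwise also fixes $\sigma$ pointwise.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:completion}, the space $N=(\sigma\cup\Delta,d)$ is a connected topological manifold with boundary $\Delta$. In the isometry group of a connected, locally compact metric space, point stabilizers are compact~\cite[Theorem I.4.7]{KN}. So the group $I$ of isometries of $N$ that fix $\Delta$ pointwise is compact.

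Let $d_\sigma$ be the Riemannian distance on $\sigma$. Then $\delta\leq d\leq d_\sigma$. By the formula in Theorem~\ref{th:cone}, the ratio $\delta/d_\sigma$ tends to one, locally uniformly, as two points merge. Hence $I$ acts on $\sigma$ by Riemannian isometries. This action is continuous and faithful, and the isometry group of a Riemannian manifold is a Lie group~\cite[Theorem VI.3.4]{KN}. So $I$ is a compact Lie group.

If $I$ is nontrivial, it contains a nontrivial element of finite order. Extend this element to the double of $N$ by the identity on the second copy. The result is a nontrivial periodic homeomorphism of a connected manifold that fixes a nonempty open set. Newman's theorem~\cite{Newman} says that no such homeomorphism exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:isometries}]
By Proposition~\ref{prop:completion}, an isometry of $(CV,d)$ is a homeomorphism in the usual topology, and it extends to $\cA$. By Lemma~\ref{lem:simplices}, after composition with a unique element of $\Out(F)$ it preserves every open simplex of $CV$. Lemmas~\ref{lem:fix flat} and~\ref{lem:inward} show that it then fixes the simplex of every rose pointwise. Every other simplex has a face of codimension one in $CV$. By Lemma~\ref{lem:inward} and induction on dimension, the isometry is the identity.
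\end{proof}

\section{Proof of Theorem~\ref{th:torsion}}\label{sec:torsion}

The link between torsion and distance is the action of the Fox Jacobian on $H$. Let $R$ be the standard rose with edges of length one. Choose $\Phi\in\phi$ and write $\Gamma_\phi=\langle F,t\mid t^{-1}gt=\Phi(g)\rangle$. Let $f$ be the self-map of the Cayley tree $\widetilde R$ that agrees with $\Phi$ on vertices and sends edges to reduced paths. Define
\[ D_i=\ell^2(\Gamma_\phi)\otimes_{\ZZ F}C_i(\widetilde R),\qquad J(\xi\otimes c)=\xi t\otimes f_*c. \]
On $D_0=\ell^2(\Gamma_\phi)$, the operator $J$ is right multiplication by $t$. On $D_1=\ell^2(\Gamma_\phi)^r$, it is right multiplication by $t$ times the Fox Jacobian of $\Phi$. The operator $1-J$ is injective, and
\begin{equation}\label{eq:torsion}
-\rho^{(2)}(\Gamma_\phi)=\log\det\bigl((1-J)|_{D_1}\bigr),\qquad\rho^{(2)}(\Gamma_{\phi^n})=n\rho^{(2)}(\Gamma_\phi)\quad(n\geq1).
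\end{equation}
See~\cite[Section 7.4]{Luck} and~\cite[Sections 3 and 4]{Clay}. As in~\cite{Clay}, we will pass to powers to remove additive errors.

\begin{lemma}\label{lem:torsion}
The operator $M=q_R^{-1}q_{R\phi}$ satisfies
\[ -2\rho^{(2)}(\Gamma_\phi)\leq\Tr\log^+M+(r-1)\log4\qquad\text{and}\qquad\Tr M\leq\sum_i\abs{\Phi(x_i)}. \]
\end{lemma}

\begin{proof}
The boundary map $D_1\to D_0$ is onto and commutes with $J$. Its kernel $Z=\bigoplus_kt^k\otimes H$ is the module induced from $H$. Let $J_Z$ be the restriction of $J$ to $Z$. Since $\det(1-t)=1$, the block triangular formula and \eqref{eq:torsion} give $-\rho^{(2)}(\Gamma_\phi)=\log\det(1-J_Z)$.

We have $J_Z(t^k\otimes z)=t^{k+1}\otimes f_*z$ and $q_R(f_*z)=q_{R\phi}(z)$. So $J_Z^*J_Z$ is induced from $M$. The first inequality now follows from monotonicity of the determinant and
\[ (1-J_Z)^*(1-J_Z)\leq2(1+J_Z^*J_Z)\leq4\max(1,J_Z^*J_Z). \]

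For the second, $\Tr M=\norm{J_Z}_2^2\leq\norm{J|_{D_1}}_2^2$. The image under $f$ of an edge labeled $x_i$ is an embedded path with $\abs{\Phi(x_i)}$ edges. Hence $\norm{J|_{D_1}}_2^2=\sum\abs{\Phi(x_i)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:torsion}]
Put $M_n=q_R^{-1}q_{R\phi^n}$ and $L_n=\Tr\log^+M_n$. By \eqref{eq:torsion} and Lemma~\ref{lem:torsion},
\[ -2\rho^{(2)}(\Gamma_\phi)\leq\liminf_{n\to\infty}L_n/n. \]
Invariance of $\fD$ gives $\Tr\log M_n=0$, so that also $L_n=\Tr\log^+M_n^{-1}$. By Cauchy--Schwarz and Theorem~\ref{th:cone},
\[ L_n=\tfrac12\Tr\abs{\log M_n}\leq\tfrac12\sqrt{r-1}\,\norm{\log M_n}_2\leq\tfrac12\sqrt{r-1}\;d(R,R\phi^n). \]
This proves the first inequality.

For the second, let $\theta_n$ be the dimension of the spectral subspace on which $M_n>1$. We have $\Tr M_n^{\pm1}\geq r-1\geq1$. Apply Jensen's inequality on this subspace and on its complement, and use $\theta\log(1/\theta)\leq1$. This gives
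\[ L_n\leq\theta_n\log\Tr M_n+1\qquad\text{and}\qquad L_n\leq(r-1-\theta_n)\log\Tr M_n^{-1}+1. \]
By equivariance, $\Tr M_n^{-1}=\Tr M_{-n}$. Lemma~\ref{lem:torsion} and \eqref{eq:stretch} bound the exponential growth rate of $\Tr M_{\pm n}$ by $\lambda(\phi^{\pm1})$. So if $\theta$ is a limit point of the sequence $(\theta_n)$, then
\[ -2\rho^{(2)}(\Gamma_\phi)\leq\min\bigl\{\theta\log\lambda(\phi),\ (r-1-\theta)\log\lambda(\phi^{-1})\bigr\}. \]
The minimum is largest when its two terms agree, and this gives the stated bound.
\end{proof}

\end{document}
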